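\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{fact}[subsection]{Fact}
\newtheorem{defn}[subsection]{Definition}

\def\BBZ{{\mathbb Z}}
\def\P{{\mathbf P}}
\def\E{{\mathbf E}}
\def\CP{{\mathcal P}}
\def\ep{\epsilon}
\def\hs{\hfill $\square$}

\begin{document}

\title{Critical long-range percolation on the line: Continuity and jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Join two integers at distance $x$ with probability $1-e^{-\beta J(x)}$, where $J$ is summable and non-increasing. Let $\theta(\beta)$ be the density of the infinite cluster. It is known that $\theta$ jumps at the critical point $\beta_c$ if $J(x)=x^{-2}$, and that it is continuous if $J(x)=x^{-a}$ with $1<a<2$. We decide between these alternatives for every $J$. Set
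$$\kappa=\liminf_{N\to\infty}\frac1{\log N}\sum_{x\ge1}\min\{x,N\}J(x).$$
If there is a phase transition, then $\beta_c\theta(\beta_c)^2$ equals $1/\kappa$ up to an absolute constant factor. In particular, the transition is continuous if and only if $\kappa=\infty$.
\end{abstract}

\maketitle

\section{Overview}

A basic question about a percolation model is whether there is an infinite cluster at the critical point. We study this question for long-range percolation on $\BBZ$. A {\it kernel} is a summable function $J:\{1,2,\dots\}\to[0,\infty)$. Given $\beta\ge0$, each edge $\{u,v\}$ is open with probability
$$1-e^{-\beta J(|u-v|)},$$
independently of the others. We write $\theta(\beta)$ for the probability that the cluster of $0$ is infinite, and set $\beta_c=\inf\{\beta\,|\,\theta(\beta)>0\}$.

\vskip2mm

On the line both answers occur. Aizenman and Newman \cite{AN} proved that $\theta(\beta_c)>0$ for $J(x)=x^{-2}$. This is the percolation form of an effect predicted by Thouless \cite{Tho}. Berger \cite{Ber} proved that $\theta(\beta_c)=0$ for $J(x)=x^{-a}$, $1<a<2$. These theorems leave open which kernels produce a jump. As far as we know, the answer was not known even for $J(x)=x^{-2}\log(x+1)$.

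\vskip2mm

We solve this problem for all non-increasing kernels, and for a somewhat larger class. The answer depends only on the total weight of the edges leaving an interval of length $N$. The transition is continuous exactly when the ratio of this weight to $\log N$ tends to infinity. Otherwise the lower limit of the ratio determines $\beta_c\theta(\beta_c)^2$ within a constant factor.

\vskip2mm

The paper is arranged as follows.

\begin{itemize}

\item Section 2 fixes the notation and presents the two-ghost inequality in the form in which we need it.

\item In Section 3 we review earlier work, give some examples and state the results. The main one is Theorem \ref{main}.

\item Section 4 proves the upper bound on $\theta(\beta_c)$, and with it continuity. The main new tool is Lemma \ref{thin}, which says that few vertices belong to clusters that are long but small.

\item Section 5 proves the lower bound, which holds for every kernel, and completes the proof of Theorem \ref{main}.

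\end{itemize}

\section{The two-ghost inequality}

Let $w$ be a non-negative function on edges. In {\it percolation with weights $w$} we take independent Poisson variables $N_e$ with means $w(e)$, and call $e$ open if $N_e\ge1$. Percolation with a kernel $j$ is the case $w(e)=j(|e|)$, where $|e|$ is the length of $e$. Thus the model of Section 1 has kernel $\beta J$. The cluster of $u$ is $C(u)$, and $\partial S$ is the set of edges with exactly one end in $S$. Logarithms are natural. For a kernel $j$ we set
$$T_j(n)=\sum_{x\ge n}j(x),\qquad H_j(N)=\sum_{n=1}^NT_j(n)=\sum_{x\ge1}\min\{x,N\}j(x),$$
and we omit the subscript when $j=J$. The edges leaving an interval of $N$ integers have total weight $2H_j(N)$. Our main parameter is
$$\kappa=\liminf_{N\to\infty}\frac{H(N)}{\log N}\in[0,\infty].$$

We use two standard consequences of summability. First, $\beta_c>0$. Second, each probability $\P(|C(0)|\ge n)$ is continuous in $\beta$, so $\theta$ is right-continuous.

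\vskip2mm

The following lemma is a finite-volume form of Hutchcroft's weighted two-ghost inequality \cite{Hut}, which builds on the work of Aizenman, Kesten and Newman \cite{AKN}. An interval is not a transitive graph, so we repeat the argument.

\begin{lemma}\label{ghost}
Consider percolation with kernel $j$ on an interval $I$ of $D$ integers, and let $t>0$. Define $d(x)$ so that $Dd(x)$ is the expected number of pairs $\{u,u+x\}\subset I$ whose ends lie in two different clusters, both of size at least $t$. Then
$$\sum_{x\ge1}j(x)d(x)^2\le 36^2/t.$$
\end{lemma}

{\bf \noindent Proof of Lemma \ref{ghost}.} Denote the sum by $Q$. Color each vertex green with probability $1-e^{-1/t}$, independently of everything else. A cluster is green if it has a green vertex. Let $g(e)\in\{0,1,2\}$ be the number of green clusters meeting $e$. For a cluster $C$ set
$$h(C)=\sum_{e\subset I,\ e\cap C\ne\emptyset}d(|e|)\big(N_e-j(|e|)\big).$$
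The event $g(e)\ge1$ is independent of $N_e$, while $g(e)=2$ forces $N_e=0$. Therefore
$$-\E\sum_{C\ {\rm green}}h(C)=\sum_ed(|e|)j(|e|)\P(g(e)=2)\ge(1-e^{-1})^2DQ\ge0.39DQ.$$
Given the edges, $C$ is green with probability at most $|C|/\max\{t,|C|\}$. So the left hand side is at most
$$\sum_{u\in I}\E\frac{|h(C(u))|}{\max\{t,|C(u)|\}}.$$

Explore $C(u)$ one vertex at a time, revealing $N_e$ for all unrevealed edges at the current vertex. The partial sums of $h(C(u))$ form a martingale which stops after $|C(u)|$ steps. Each step has conditional variance at most $2Q$. By Doob's inequality, the largest absolute value up to time $n$ has expectation at most $2\sqrt{2Qn}$. Splitting according to the size of $C(u)$, we get
$$\E\frac{|h(C(u))|}{\max\{t,|C(u)|\}}\le\sum_{i\ge0}\frac{2\sqrt{2Q\cdot2^{i+1}t}}{2^it}\le14\sqrt{Q/t}.$$
Thus $0.39Q\le14\sqrt{Q/t}$, which gives the claim. \hs

\section{The density at the critical point}

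\subsection{Some previous results}

Newman and Schulman \cite{NS} showed that $\beta_c<\infty$ for $J(x)=x^{-a}$ with $1<a\le2$. The result of Aizenman and Newman \cite{AN} is as follows.

\begin{theorem}\label{AN}
Let $\lambda=\limsup_{x\to\infty}x^2J(x)$ be finite. If $\theta(\beta)>0$, then $\beta\lambda\theta(\beta)^2\ge1$.
\end{theorem}

It was extended to Ising and Potts models in \cite{ACCN}. The inverse-square case was studied further by Imbrie and Newman \cite{IN}, and Duminil-Copin, Garban and Tassion \cite{DGT} gave short proofs of its main properties.

\vskip2mm

In the other direction there is Berger's theorem \cite{Ber}. We quote it in the form proved by Hutchcroft \cite{Hut}, who also obtained a power-law bound on the size of the critical cluster.

\begin{theorem}\label{BH}
If $J(x)\ge cx^{-a}$ for all $x$, with constants $c>0$ and $a<2$, then $\theta(\beta_c)=0$.
\end{theorem}

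Both proofs use a power gain over $x^{-2}$, and so does the work of M\"onch \cite{Mon} on inhomogeneous models. Recent preprints establish continuity on locally finite quasi-transitive graphs with a non-trivial threshold \cite{OAI}, and for fast decaying kernels in dimension at least two \cite{Pei}. They do not concern the present model, where Theorem \ref{AN} shows that continuity can fail.

\subsection{Three staircases}\label{stairs}

Two kinds of kernels escape both theorems above. In the first, $x^2J(x)$ tends to infinity more slowly than any power. In the second, $x^2J(x)$ oscillates. Here is an example of the second kind.

\vskip2mm

{\it \noindent The construction.} Let $x_k=2^{2^k}$ and
$$J(x)=\sum_{k\ge1:\ x_k\ge x}\frac{b_k}{x_k^2},$$
where $b_k$ is one of the sequences $2^k/k$, $2^k$ and $k2^k$. In all three cases $J$ is non-increasing, and $x^2J(x)$ has lower limit $0$ and upper limit $\infty$. For $x_k\le N<x_{k+1}$, the quantity $H(N)$ has order $b_k$, while $\log N$ has order $2^k$. So $\kappa$ is zero in the first case, positive and finite in the second, and infinite in the third.

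\vskip2mm

We are going to see that the first kernel has no transition, the second has a jump, and the third has a continuous transition. Hence the upper and lower limits of $x^2J(x)$ do not decide the matter.

\subsection{When $\theta$ jumps}

\begin{defn}\label{regular}
Let $A\ge1$. A kernel $J$ is $A$-regular if there is a non-increasing kernel $J_0\le J$ such that, for every $n\ge1$,
$$\sum_{n\le x<2n}J(x)\le A\sum_{n\le x<2n}J_0(x).$$
\end{defn}

Every non-increasing kernel is $1$-regular. Every kernel within constant factors of a non-increasing one is $A$-regular for some $A$. Our main result is the following, where $1/\infty=0$.

\begin{theorem}\label{main}
Let $J$ be an $A$-regular kernel. If $\kappa=0$, then $\beta_c=\infty$. If $\kappa>0$, then $\beta_c<\infty$ and
$$\frac1\kappa\le\beta_c\,\theta(\beta_c)^2\le\frac{10^8A}{\kappa}.$$
In particular, for $\kappa>0$ we have $\theta(\beta_c)=0$ if and only if $\kappa=\infty$.
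\end{theorem}

A regular kernel other than $0$ has $J(1)>0$. So by \cite{AKN}, the only possible discontinuity of $\theta$ is at $\beta_c$. This gives

\begin{corollary}\label{cont}
For a non-increasing kernel, $\theta$ is continuous on $[0,\infty)$ if and only if $\kappa=0$ or $\kappa=\infty$.
\end{corollary}

If $x^2J(x)$ converges in $[0,\infty]$, then its limit is $\kappa$. So for non-increasing kernels the power gain in Theorem \ref{BH} can be replaced by any gain that tends to infinity.

\begin{corollary}\label{slow}
If $J$ is a non-increasing kernel and $x^2J(x)\to\infty$, then there is almost surely no infinite cluster at $\beta_c$.
\end{corollary}

\subsection{The two halves of the theorem}

The upper bound in Theorem \ref{main} comes from the following statement, which is the main part of the paper.

\begin{theorem}\label{upper}
Let $J$ be an $A$-regular kernel. If $\theta(\beta)>0$ and $\beta\kappa\theta(\beta)^2\ge10^8A$, then $\theta(\beta')>0$ for some $\beta'<\beta$.
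\end{theorem}

The lower bound needs no regularity. Since $\kappa\le\limsup x^2J(x)$, it strengthens Theorem \ref{AN}.

\begin{theorem}\label{lower}
Let $J$ be any kernel. If $\theta(\beta)>0$, then $\beta\kappa\theta(\beta)^2\ge1$.
\end{theorem}

We have not tried to optimize the constant $10^8$. Our proof of Theorem \ref{upper} uses regularity in an essential way, and we leave the following open.

\vskip2mm

{\bf \noindent Question.} {\it Does $\kappa=\infty$ imply $\theta(\beta_c)=0$ for kernels which are not regular, for instance for kernels supported on the powers of two?}

\section{Proof of Theorem \ref{upper}}

We first sketch the argument. As in \cite{Ber}, we look for a condition on a finite interval which holds at $\beta$ and implies percolation. Such a condition survives a small decrease of $\beta$.

\vskip2mm

The first step is to find a scale $D$ and a number $B$ such that, as a function of $\log N$, $H(N)$ grows at rate $O(B)$ before $D$ and at rate at least $B$ after $D$. A set of $s=MD/B$ vertices then has about $M$ open edges longer than $D$, where $M$ is a large constant. Cut $\BBZ$ into intervals of length $D$. Suppose that in most of them a positive fraction of the vertices lie in internal clusters of size at least $s$. We show that the long edges then join infinitely many of these clusters. We never have to join two clusters in the same interval, which is important because $s$ can be much smaller than $D$.

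\vskip2mm

It remains to find the clusters of size $s$. Deleting all edges longer than $\ep D$ leaves almost every vertex of the infinite cluster in a piece of size at least $s$. The difficulty is that such a piece might be spread over a distance much larger than $D$. Counting the open edges which leave an interval only yields internal clusters of size about $D/H(D)$, and this can be too small by a factor $\log D$. Lemma \ref{thin} removes the loss.

\vskip2mm

The first five subsections prepare the tools, and the last one combines them.

\subsection{Choosing the scale}

\begin{lemma}\label{scale}
Let $J$ be any kernel.

{\rm (a)} If $\kappa<\gamma<\infty$, there are arbitrarily large integers $R$ such that
$$H(R)-H(n)\le\gamma\log(R/n)\qquad(1\le n\le R).$$

{\rm (b)} If $\kappa>0$, there is a sequence of pairs $(R,B)$ with $R\to\infty$ such that
\begin{align}
H(R)-H(n)&\le4B\log(R/n)\qquad(1\le n\le R),\label{past}\\
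H(N)-H(R)&\ge B\log(N/R)\qquad(N\ge R).\label{future}
\end{align}
Here $B=\kappa/2$ if $\kappa$ is finite, and $B\to\infty$ otherwise.
\end{lemma}

{\bf \noindent Proof of Lemma \ref{scale}.} In (a), the sequence $H(N)-\gamma\log N$ is unbounded from below. Take for $R$ any index at which it is smaller than at all earlier indices.

\vskip2mm

For (b) with $\kappa$ finite, take $R_0$ from (a) with $\gamma=4B$. The sequence $H(N)-B\log N$ tends to infinity. Let $R$ minimize it over $N\ge R_0$. This gives (\ref{future}), and it gives (\ref{past}) for $n\ge R_0$. For $n<R_0$, add the inequality of (a) at $R_0$.

\vskip2mm

If $\kappa=\infty$, take any $B>0$ and let $R$ minimize $H(N)-B\log N$ over all $N\ge1$. Both inequalities follow. Moreover, (\ref{future}) with $N=R+1$ gives $T(1)\ge B/(R+1)$, so $R\to\infty$ as $B\to\infty$. \hs

\vskip2mm

Since $T$ is non-increasing, $\frac n2T(n)\le H(R)-H(\lfloor n/2\rfloor)$ for $2\le n\le R$. So (\ref{past}) implies
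\begin{equation}\label{tail}
T(n)\le\frac{8B}{n}\log\frac{3R}{n}\qquad(2\le n\le R).
\end{equation}

\subsection{Long clusters are not small}

The {\it margin} of an interval consists of its first $r$ and its last $r$ vertices.

\begin{lemma}\label{thin}
Let $J$ be $A$-regular, let $r\ge1$ be an integer and let $s>0$. Consider percolation with kernel $J$ on an interval $I$ of $D$ integers, using only edges of length at most $r$. Let $W$ be the set of vertices whose cluster meets the margin and has fewer than $s$ vertices. Then $|W|\le2r+16s+Y$, where $Y\ge0$ is a random variable with
$$\E Y\le300D\Big(\frac{A^2\sigma^2s}{D^2}\Big)^{1/4},\qquad\sigma^2=\sum_{x\le2r}x^2J(x).$$
\end{lemma}

The gain is that the second moment of $J$ appears, rather than the first. The reason behind the lemma is that many small clusters cannot all reach the margin without jumping over each other, and Lemma \ref{ghost} limits the number of such jumps.

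\vskip2mm

{\bf \noindent Proof of Lemma \ref{thin}.} Let $t<s$ be one of the numbers $1,2,4,\dots$. Let $X_t$ be the number of pairs $(C,z)$ where $C$ is a cluster of size at least $t$, the vertex $z$ lies in another cluster of size at least $t$, and $\min C<z<\max C$. We first show that
\begin{equation}\label{Xt}
\E X_t\le204AD\sigma/\sqrt t.
\end{equation}

For each such pair, $C$ has an open edge $\{u,v\}$ with $u<z<v$. Fix $u<z<v$ with $v-u\le r$, and consider the event
$$z\notin C(u)\cup C(v),\qquad|C(z)|\ge t,\qquad|C(u)\cup C(v)|\ge t.$$
It is independent of the state of $\{u,v\}$, and this edge is open with probability at most $J(v-u)$. On this event, one of the pairs $\{u,z\}$ and $\{z,v\}$ has its ends in different clusters of size at least $t/2$. Define $d$ as in Lemma \ref{ghost}, for our truncated kernel and the threshold $t/2$. Summing over $u,z,v$ we obtain
$$\E X_t\le2D\sum_{y\le r}d(y)\sum_{y\le x\le r}J(x)\le2AD\sum_{y\le r}d(y)\sum_{y\le x<2r}J_0(x).$$
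In the second step we covered $[y,r]$ by the intervals $[2^iy,2^{i+1}y)$ with $2^iy\le r$.

Set $f(y)=d(y)\sqrt{J(y)}$ for $y\le r$, and $f(y)=0$ for $y>r$. Lemma \ref{ghost} says that $\|f\|_2\le36\sqrt{2/t}$. For $y\le x$ we have $J_0(x)\le J_0(y)\le J(y)$, and therefore
$$\E X_t\le2AD\sum_{x<2r}x\sqrt{J_0(x)}\cdot\frac1x\sum_{y\le x}f(y).$$
By Hardy's inequality, the sequence $\frac1x\sum_{y\le x}f(y)$ has $\ell^2$ norm at most $2\|f\|_2$. Now (\ref{Xt}) follows from the Cauchy--Schwarz inequality.

\vskip2mm

Next, let $W_t$ be the set of vertices of $W$ outside the margin whose cluster has size in $[t,2t)$. We count the ordered pairs $(u,z)\in W_t\times W_t$ with
\begin{equation}\label{span}
\min C(u)\le z\le\max C(u).
\end{equation}
Split $W_t$ into two classes, according to whether or not the cluster meets the left part of the margin. If $u$ and $z$ are in the first class and $z\le u$, then (\ref{span}) holds. If they are in the second class and $z\ge u$, it holds as well. So there are at least $|W_t|^2/4$ pairs.

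On the other hand, at most $2t|W_t|$ of the pairs have $z\in C(u)$, and at most $2tX_t$ of them have $z\notin C(u)$. Thus $|W_t|^2\le8t|W_t|+8tX_t$, which implies
$$|W_t|\le8t+\sqrt{8tX_t}.$$
Sum this over $t$ and set $Y=\sum_t\sqrt{8tX_t}$. We have $\sum_t8t\le16s$. By (\ref{Xt}),
$$\E Y\le41\sqrt{AD\sigma}\sum_tt^{1/4}\le300\sqrt{AD\sigma}\,s^{1/4},$$
as claimed. \hs

\subsection{Counting cuts}

We need a sufficient condition for percolation which is uniform in the kernel. It is proved by a Peierls argument in which the cuts are counted by a random contraction algorithm. Counting cuts in this way is an idea of Karger \cite{Kar}. For its use in deducing percolation from isoperimetric inequalities, see Hartarsky, Severo and Teixeira \cite{HST} and the references there. The lemma below is a variant of that method, in which sets of different sizes use different parts of the weight. Set
$$n_m=2^{2^m-1}\qquad(m=0,1,2,\dots).$$

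\begin{lemma}\label{cuts}
Let $w$ be a weight on the edges of $\BBZ$ with finite sum at each vertex. Suppose that $w\ge\sum_{m\ge0}w_m$, where $w_m\ge0$ and $w_m(\partial U)\ge256\cdot2^m$ for every finite set $U$ with $|U|\ge n_m$. Then in percolation with weights $w$, the cluster of $0$ is finite with probability at most $e^{-64}$.
\end{lemma}

{\bf \noindent Proof of Lemma \ref{cuts}.} Replace $w_m$ by $w_m/2+2^{-m-2}w$. We then have
$$\sum_mw_m\le w,\qquad w_m\ge2^{-m-2}w,\qquad w_m(\partial U)\ge\Phi_m:=128\cdot2^m\ \ \hbox{if }|U|\ge n_m.$$
Fix a finite set $\Lambda$ containing $0$. It suffices to show that $\P(C(0)\subset\Lambda)\le e^{-64}$. By a {\it cut} we mean a set $S$ with $0\in S\subset\Lambda$. It is {\it closed} if $\partial S$ has no open edge.

\vskip2mm

{\it \noindent The algorithm.} Start with the partition of $\BBZ$ whose cells are $\BBZ\backslash\Lambda$ and the single points of $\Lambda$. At any time, the cell containing $0$ and the infinite cell are the {\it roots}. As long as there is another cell, choose a smallest such cell $U$, breaking ties by a fixed rule. We say that $U$ is {\it active}. Its {\it level} is the $m$ with $n_m\le|U|<n_{m+1}$. Pick $e\in\partial U$ with probability
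$$p(e)=w_m(e)/w_m(\partial U),$$
and merge the two cells which meet $e$. This turns the partition $\CP$ into a partition $\CP/e$. The roots are never merged with each other. The output is the final cell of $0$. Let $\pi(S)$ be the probability that the output is $S$.

\vskip2mm

Fix a cut $S$, and call $S$ and $\BBZ\backslash S$ the two sides. For a finite set $U$ lying on one side, let $\partial^-U=\partial U\cap\partial S$ and $\partial^+U=\partial U\backslash\partial S$. We call $U$ {\it loose} if $w(\partial^+U)<w(\partial^-U)$. Let $\CP$ be a partition in which every cell lies on one side. Define $Z_S(\CP)$ as the probability, in percolation, of the following event: every loose set $U$ which is a union of non-root cells of $\CP$ has an open edge in $\partial^+U$. Denote the initial partition by $\CP_0$.

If $C(0)\subset\Lambda$, then there is a closed cut. Take one, $S$, for which $w(\partial S)$ is smallest. Moving a loose subset $U$ of $\Lambda\backslash\{0\}$ to the other side gives a cut of smaller weight, so $\partial^+U$ has an open edge. The sets $\partial^+U$ are disjoint from $\partial S$. By independence,
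\begin{equation}\label{peierls}
\P(C(0)\subset\Lambda)\le\sum_Se^{-w(\partial S)}Z_S(\CP_0).
\end{equation}
We are going to prove that
\begin{equation}\label{Zpi}
Z_S(\CP_0)\le e^{w(\partial S)/2}\pi(S).
\end{equation}
Since $w(\partial S)\ge\Phi_0=128$ and $\sum_S\pi(S)=1$, the lemma follows from (\ref{peierls}) and (\ref{Zpi}).

\vskip2mm

{\it \noindent One step.} Let $U$ be the active cell of $\CP$, and let $m$ be its level. We call $U$ {\it exceptional} if $w_m(\partial^+U)<\Phi_m/4$. Define the cost $c(U)$ to be $4w_m(\partial^-U)/\Phi_m$, with an additional term $\log(2^{m+2}\Phi_m)$ if $U$ is exceptional. We claim that
\begin{equation}\label{step}
Z_S(\CP)\le e^{c(U)}\sum_{e\in\partial^+U}p(e)Z_S(\CP/e).
\end{equation}
For $e\in\partial^+U$, the event defining $Z_S(\CP)$ implies the one defining $Z_S(\CP/e)$, and the latter does not depend on the state of $e$. If $U$ is not exceptional, then
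$$p(\partial^+U)\ge\big(1+4w_m(\partial^-U)/\Phi_m\big)^{-1}\ge e^{-c(U)},$$
and (\ref{step}) follows. If $U$ is exceptional, then
$$e^{c(U)}\ge2^{m+2}\big(\Phi_m+w_m(\partial^-U)\big)\ge2^{m+2}w_m(\partial U)\ge2^{m+3},$$
and there are two cases.

\vskip2mm

(I) $U$ is not loose. Then $w_m(\partial^+U)\ge2^{-m-3}w(\partial U)$. So $p(\partial^+U)\ge2^{-m-3}$, which is enough.

\vskip2mm

(II) $U$ is loose. Then the event defining $Z_S(\CP)$ requires an open edge in $\partial^+U$, so
$$Z_S(\CP)\le\sum_{e\in\partial^+U}w(e)Z_S(\CP/e)\le2^{m+2}w_m(\partial U)\sum_{e\in\partial^+U}p(e)Z_S(\CP/e).$$
This proves (\ref{step}).

\vskip2mm

{\it \noindent The total cost.} Consider a run of the algorithm which never picks an edge of $\partial S$. Its output is $S$, and $Z_S=1$ for its final partition. By iterating (\ref{step}), we obtain (\ref{Zpi}) provided that the costs along any such run add up to at most $w(\partial S)/2$.

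An active cell is merged either with a root or with a cell at least as large. Hence two active cells of the run are either disjoint, or one contains the other and is at least twice as large. Since $n_{m+1}/n_m=2^{2^m}$, a vertex lies in at most $2^m$ active cells of level $m$. The terms $4w_m(\partial^-U)/\Phi_m$ of level $m$ therefore add up to at most
$$\frac{4}{\Phi_m}\cdot2^m\cdot2w_m(\partial S)=\frac{w_m(\partial S)}{16}.$$

The exceptional cells of level $m$ form a forest under inclusion. For a member $U$ with at most one child, let $U'$ be what remains of $U$ after the child, if any, is removed. Then $|U'|\ge n_m$ and $w_m(\partial^+U')<\Phi_m/2$, so $w_m(\partial^-U')\ge\Phi_m/2$. The sets $U'$ are disjoint, so there are at most $4w_m(\partial S)/\Phi_m$ of them. At least half of the members of a forest have at most one child. Thus there are at most $8w_m(\partial S)/\Phi_m$ exceptional cells of level $m$. As $\log(2^{m+2}\Phi_m)\le7\cdot2^m$, their additional terms add up to at most $7w_m(\partial S)/16$.

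So level $m$ costs at most $w_m(\partial S)/2$. Summing over $m$ completes the proof. \hs

\subsection{Kernels with logarithmic boundary}

\begin{lemma}\label{log}
Let $j$ be a non-increasing kernel with $H_j(N)\ge5120(1+\log N)$ for all $N\ge1$. Then in percolation with kernel $j$, the cluster of $0$ is infinite with positive probability.
\end{lemma}

{\bf \noindent Proof of Lemma \ref{log}.} Let $\nu_r$ be the kernel which equals $1/r$ on $[1,r]$ and vanishes elsewhere. Then $j=\sum_ra_r\nu_r$, where $a_r=r(j(r)-j(r+1))\ge0$.

Let $U$ be a finite set with $|U|\ge n$. Among the $r$ integers following the $i$th largest element of $U$, at least $r-i+1$ are outside $U$. The same holds on the left. Hence
\begin{equation}\label{layer}
\nu_r(\partial U)\ge\min\{r,n\}.
\end{equation}
Set $\Psi_m=512\cdot2^m$. We are going to find numbers $a_{r,m}\ge0$ such that
\begin{equation}\label{share}
\sum_ma_{r,m}\le2a_r,\qquad\sum_ra_{r,m}\min\{r,n_m\}=\Psi_m.
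\end{equation}
By (\ref{layer}), Lemma \ref{cuts} then applies with $w_m=\frac12\sum_ra_{r,m}\nu_r$.

Since $H_{\nu_r}(N)\le\min\{r,N\}$ and $1+\log n_m\ge2^{m-1}$, our assumption gives $\sum_ra_r\min\{r,n_m\}\ge5\Psi_m$. So each $m$ can be assigned to one of two cases.

\vskip2mm

(I) $\sum_{r\le n_m}ra_r\ge2\Psi_m$. Let $ra_{r,m}$ be the length of the intersection of the real intervals $[\sum_{i<r}ia_i,\sum_{i\le r}ia_i]$ and $[\Psi_m,2\Psi_m]$. Only indices $r\le n_m$ contribute.

\vskip2mm

(II) $\sum_{r>n_m}a_r\ge3\Psi_m/n_m$. Put $\tau_m=\sum_{i\ge m}\Psi_i/n_i$, and note that $\tau_m\le3\Psi_m/n_m$. Let $a_{r,m}$ be the length of the intersection of $[\sum_{i>r}a_i,\sum_{i\ge r}a_i]$ and $[\tau_{m+1},\tau_m]$. Only indices $r>n_m$ contribute.

\vskip2mm

In both cases the equality in (\ref{share}) holds. Within each case, different values of $m$ use non-overlapping intervals, and this gives the inequality in (\ref{share}). \hs

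\subsection{A finite criterion}

Given $D$, $s$ and $L$, we call an interval of $D$ integers {\it good} if, in the percolation restricted to this interval, at least $L$ vertices lie in clusters of size at least $s$. Otherwise it is {\it bad}. Set $K=4\cdot5120$.

\begin{lemma}\label{criterion}
Let $J_0\le J$ be non-increasing, let $D$ be a positive integer and let $\beta,s,L>0$. Define a kernel $j$ by
$$j(i)=\beta sL\,J_0((i+1)D).$$
Suppose that $H_j(N)\ge K(1+\log N)$ for all $N\ge1$. Suppose also that, at the parameter $\beta$, an interval of $D$ integers is bad with probability $\eta\le\frac12e^{-T_j(1)}$. Then $\theta(\beta)>0$.
\end{lemma}

{\bf \noindent Proof of Lemma \ref{criterion}.} The intervals $I_i=[iD,(i+1)D)$ are good independently of each other. Consider the following auxiliary model on $\BBZ$: run percolation with kernel $j$, and then delete all edges at those $i$ for which $I_i$ is bad.

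We compare our model with the auxiliary one by an exploration, similar to the one used for covering graphs in \cite{BS}. Condition on the edges inside the intervals, and assume that $I_0$ is good. Declare $0$ {\it reached}, and select a cluster of $I_0$ of size at least $s$. Given a reached index $i$ and an unreached index $i'$ with $I_{i'}$ good, we {\it test} the pair $(i,i')$ by looking for an open edge from the selected cluster of $I_i$ to some cluster of $I_{i'}$ of size at least $s$. If there is one, then $i'$ is reached, and we select such a cluster of $I_{i'}$. We always test the first available untested pair in a fixed enumeration.

Different tests look at different edges. Each test involves at least $sL$ edges of length less than $(|i-i'|+1)D$. So, given the past, it succeeds with probability at least $1-e^{-j(|i-i'|)}$. It follows that the reached set stochastically dominates the cluster of $0$ in the auxiliary model. All selected clusters are connected to each other. Thus it suffices to show that the auxiliary model percolates.

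\vskip2mm

By Lemma \ref{log}, the kernel $j/4$ percolates. Fix $n\ge2$ and a finite set $\Lambda$, and let $\mathcal A$ be the event that the cluster of $0$ within $\Lambda$ has at least $n$ vertices. We show that $\mathcal A$ is at least as likely in the auxiliary model as under the kernel $j/4$. Letting $\Lambda$ and then $n$ grow will finish the proof.

Go through the vertices $v$ of $\Lambda$ one by one. At $v$, cancel the deletion rule and halve the weights of all edges at $v$. At the end every edge has been halved twice, so we only need to check that one such change does not increase $\P(\mathcal A)$. Condition on the edges not at $v$ and on the deletions at the other vertices. If $\mathcal A$ occurs with no edge at $v$, there is nothing to prove. Otherwise, let $a$ be its conditional probability after the change. The halved weights at $v$ have sum at most $T_j(1)$, so $a\le1-e^{-T_j(1)}$. Before halving, the open edges at $v$ are distributed as the union of two independent samples with halved weights. So the conditional probability before the change is at least
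$$(1-\eta)\big(1-(1-a)^2\big)\ge(1-\eta)\big(1+e^{-T_j(1)}\big)a\ge a,$$
as required. \hs

\subsection{Conclusion of the proof}

Replacing $J$ by $\beta J$, we can assume that $\beta=1$. Write $\theta=\theta(1)>0$, so that $\kappa\theta^2\ge10^8A$. Take the sequence of pairs $(R,B)$ from Lemma \ref{scale}(b). All limits below are taken along this sequence. Set
$$D=\lfloor R/2\rfloor,\qquad M=\frac{16AK}{\theta},\qquad s=\frac{MD}{B},\qquad L=\frac{\theta D}{2}.$$
Notice that $M$ does not depend on $(R,B)$. Since $10^8\ge2^{11}K$, for large $R$ we have $B\ge64M/\theta$, that is,
\begin{equation}\label{small}
16s\le\theta D/4.
\end{equation}

\begin{fact}\label{good}
At $\beta=1$, the probability that an interval of $D$ integers is bad tends to $0$.
\end{fact}

{\bf \noindent Proof of Fact \ref{good}.} Fix $0<\ep\le\theta/32$ and set $r=\lfloor\ep D\rfloor$. Let $C_r(u)$ be the cluster of $u$ in $\BBZ$ formed by the open edges of length at most $r$. Given $C_r(0)$, the probability that no longer open edge meets it is at least $e^{-2|C_r(0)|T(r)}$, and in that case $C(0)=C_r(0)$. So for every $n$,
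$$\P\big(|C(0)|=\infty,\ |C_r(0)|<s\big)\le2nT(r)+e^{2sT(r)}\,\P\big(n\le|C(0)|<\infty\big).$$
The two terms correspond to $|C_r(0)|<n$ and $n\le|C_r(0)|<s$. By (\ref{tail}), $sT(r)$ is bounded in terms of $M$ and $\ep$. Letting first $R$ and then $n$ tend to infinity, we see that the left hand side tends to $0$.

Let $I$ be an interval of $D$ integers. By the ergodic theorem, the fraction of its vertices which lie in infinite clusters tends to $\theta$ in probability. Together with Markov's inequality, this shows that with probability tending to $1$, at least $7\theta D/8$ vertices $u\in I$ satisfy $|C_r(u)|\ge s$.

For such a vertex $u$, consider its cluster formed by the edges of length at most $r$ inside $I$. If this cluster avoids the margin, it equals $C_r(u)$. So either it has at least $s$ vertices, or $u$ belongs to the set $W$ of Lemma \ref{thin}. By (\ref{small}) and the choice of $\ep$, we have $|W|\le5\theta D/16+Y$. It follows that
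\begin{equation}\label{bad}
\P(I\hbox{ is bad})\le o(1)+\P(Y>\theta D/16)\le o(1)+\frac{4800}{\theta}\Big(\frac{A^2\sigma^2s}{D^2}\Big)^{1/4}.
\end{equation}
Using (\ref{tail}) once more,
$$\sigma^2\le\sum_{n\le2r}(2n-1)T(n)\le T(1)+32Br\log\frac{3eR}{2r}.$$
Since $s\le D$ and $Bs=MD$, the upper limit of $\sigma^2s/D^2$ is at most $32M\ep\log(3e/\ep)$. The left hand side of (\ref{bad}) does not depend on $\ep$, so we can let $\ep\to0$. \hs

\vskip2mm

We now check the assumptions of Lemma \ref{criterion} for $1/2\le\beta\le1$. Let $J_0$ be as in Definition \ref{regular}. Splitting $[n,\infty)$ into the intervals $[2^in,2^{i+1}n)$ shows that $T_{J_0}\ge T/A$. As $J_0$ is non-increasing,
$$T_j(n)\ge\frac{\beta sL}{D}T_{J_0}((n+1)D)\ge\frac{\theta s}{4A}T((n+1)D).$$
We sum this over $n\le N$, using that $T$ is non-increasing and that $2D\le R\le3D$. By (\ref{future}),
\begin{align*}
H_j(N)&\ge\frac{\theta s}{4AD}\big(H(2D+ND)-H(2D)\big)\\
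&\ge\frac{\theta s}{4AD}\big(H(R+ND)-H(R)\big)\\
&\ge\frac{\theta M}{4A}\log(1+N/3)\ge K(1+\log N).
\end{align*}
In the last step we used $4\log(1+N/3)\ge1+\log N$. In the other direction, (\ref{tail}) gives
$$T_j(1)\le\frac{sL}{D}T(D)\le4M\log9\le9M.$$

By Fact \ref{good}, we can fix a pair $(R,B)$ for which, at $\beta=1$, an interval of $D$ integers is bad with probability less than $\frac12e^{-9M}$. This event depends on finitely many edges, so the same bound holds for some $\beta'\in[1/2,1)$. Lemma \ref{criterion} gives $\theta(\beta')>0$, and Theorem \ref{upper} is proved. \hs

\section{Proofs of Theorem \ref{lower} and Theorem \ref{main}}

The idea behind Theorem \ref{lower} is that of \cite{AN} and \cite{DGT}. A long edge is useful only if both of its ends lie in large clusters, so its effective weight is reduced by a factor $\theta^2$. If $\kappa\theta^2<1$, the useful edges leave gaps. Here we have no pointwise bound on $J$, so we work at the scales given by Lemma \ref{scale}(a). We pass to a model in which the useful edges are conditionally independent, and find the gaps by the second moment method, as in the theory of random coverings \cite{She}.

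\vskip2mm

Assume that $\beta=1$, that $\theta=\theta(1)>0$ and, for a contradiction, that $\kappa\theta^2<1$. A vertex is isolated with positive probability, so $\theta<1$. Fix $\gamma>\kappa$, $\theta<p<p'<1$ and $\delta>0$ such that
$$\alpha:=\gamma(p'^2+\delta)<1.$$
Choose an integer $r\ge1$ such that $C(0)$ has diameter larger than $r$ with probability at most $p$. Diameters are measured in $\BBZ$. Next, choose an integer $\ell\ge r$ so large that $q=2(2r+1)T(\ell)$ satisfies
$$\sum_{n\ge2}4n^2q^{n-1}\le\delta.$$
In particular, $T(\ell)\le q<1$. Throughout this section $R$ is a large integer given by Lemma \ref{scale}(a). Implicit constants do not depend on $R$.

\subsection{Links}

An edge is {\it short} if its length is less than $\ell$, and {\it long} otherwise. A vertex is {\it big} if its cluster of short edges has diameter larger than $r$. Let $\xi_u$ be the indicator that $u$ is big. Then $\E\xi_u\le p$, and $\xi_u$ is determined by the short edges meeting $[u-r,u+r]$. So families of these variables at mutual distance at least $k=2r+\ell$ are independent.

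\vskip2mm

A {\it link} from $u_1$ to $v_n$ is a sequence of $n\ge1$ different long edges, directed as $(u_1,v_1),\dots,(u_n,v_n)$, with $|u_{i+1}-v_i|\le r$ for all $i<n$. If $n=1$, we also require that both ends are big. The weight of a link is the product of the weights of its edges. A link is open if all its edges are open.

Consider an open self-avoiding path between two big vertices. Between two consecutive long edges, it stays in one cluster of short edges. Break the sequence of long edges wherever that cluster has diameter larger than $r$. This shows that the two vertices are joined by open short edges and pairwise edge-disjoint open links.

\vskip2mm

For $x\ge1$, let $\tilde J(x)$ be the total weight of the links from $0$ to $x$ with at least two edges, and let $\tilde T=T_{\tilde J}$. A link with $n$ edges from $0$ to $[y,\infty)$ has an edge of length at least $y/(2n)$. Choosing the position of this edge first, we get
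$$\tilde T(y)\le\sum_{n\ge2}2nq^{n-1}T\Big(\Big\lceil\frac y{2n}\Big\rceil\Big).$$
For $1\le h<R$, the choice of $R$ gives
$$\sum_{y=h+1}^RT\Big(\Big\lceil\frac y{2n}\Big\rceil\Big)\le2n\Big(T(1)+\gamma\log\frac{2nR}h\Big).$$
We therefore have
\begin{equation}\label{sums}
\sum_{y=h+1}^RT(y)\le\gamma\log\frac Rh,\qquad\sum_{y=h+1}^R\tilde T(y)\le\delta\gamma\log\frac Rh+O(1).
\end{equation}
Taking $h=\lfloor R/2\rfloor$ shows that
\begin{equation}\label{far}
T(R)+\tilde T(R)=O(1/R).
\end{equation}

Define a random graph $G$ as follows. It contains the open short edges. Given these, we add {\it extra} edges by percolation with the weights
$$\mu(u,v)=J(v-u)\xi_u\xi_v+\tilde J(v-u)\qquad(u<v).$$

\begin{fact}\label{escape}
With probability tending to $1$ as $R\to\infty$, the graph $G$ connects $[-2R,2R]$ to the complement of $[-3R,3R]$.
\end{fact}

{\bf \noindent Proof of Fact \ref{escape}.} In the original model there is almost surely an infinite cluster. All degrees are finite, so it contains an infinite self-avoiding path. Suppose that this path has only finitely many big vertices. Then some vertex is the start of an open link with $n$ edges for every $n\ge2$. For a given vertex and a given $n$ this has probability at most $2T(\ell)q^{n-1}$, which tends to $0$. So almost surely some cluster contains infinitely many big vertices. Consequently, with probability tending to $1$, the set $[-2R,2R]$ is joined to the complement of $[-3R,3R]$ by open short edges and pairwise edge-disjoint open links. Call this event $\mathcal B$.

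\vskip2mm

Condition on the short edges. We use the splitting argument of van den Berg and Kesten \cite{BK}. By monotone convergence, it is enough to consider the version of $\mathcal B$ in which only a finite set of links is allowed. Take the long edges $e$ of these links one at a time, and give each link containing $e$ its own independent copy of $e$. This does not decrease the probability of $\mathcal B$. Indeed, a family of edge-disjoint links uses $e$ at most once. So if, given everything else, the event depends on $e$, then after the change it is implied by one particular copy of $e$ being open.

At the end the links are independent. For $0\le b\le1$ and $a\ge0$ we have
$$(1-e^{-a})(1-e^{-b})\le b(1-e^{-a})\le1-e^{-ab}.$$
Long edges have weight less than $1$, so a link of weight $c$ is open with probability at most $1-e^{-c}$. Identify each link with its reversal. For $u<v$, the links between $u$ and $v$ have total weight at most $\mu(u,v)$. So the connections made by the independent links are dominated by the extra edges of $G$. \hs

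\subsection{Finding a gap}

An edge $\{u,v\}$ {\it covers} the integer $z$ if $u\le z<v$. We call $z$ a {\it gap} if it is covered neither by an open short edge nor by an extra edge of length at most $R$.

\begin{lemma}\label{gap}
There is $c>0$, independent of $R$, such that an interval $I$ of $R$ integers contains a gap with probability at least $c$.
\end{lemma}

{\bf \noindent Proof of Lemma \ref{gap}.} For $z\le z'$, let $F(z,z')$ be the sum of $\mu(u,v)$ over the edges of length at most $R$ which cover both $z$ and $z'$. Set
$$V=\sum_{z\in I}e^{F(z,z)}\,{\mathbf 1}\{z\hbox{ is a gap}\}.$$
Conditioning on the short edges, we find that
$$\E V=R\,\P(\hbox{no open short edge covers }0)\ge Re^{-H(\ell)}$$
and
$$\E V^2\le2\sum_{z,z'\in I,\ z\le z'}\E e^{F(z,z')}.$$
We claim that
\begin{equation}\label{moment}
\E e^{F(z,z+h)}=O\big((R/(h+1))^{\alpha}\big)\qquad(0\le h<R).
\end{equation}
As $\alpha<1$, this gives $\E V^2=O(R^2)$. The lemma then follows from the inequality $\P(V>0)\ge(\E V)^2/\E V^2$.

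\vskip2mm

Fix $h_0\ge k$ so large that $p(e^{ka}-1)\le p'ka$ for all $0\le a\le T(h_0)$. Consider finitely many numbers $a_u\in[0,T(h_0)]$. The variables $\xi_u$ in one residue class modulo $k$ are independent. H\"older's inequality over the $k$ classes gives
\begin{equation}\label{holder}
\E\exp\Big(\sum_ua_u\xi_u\Big)\le\prod_u\big(1+p(e^{ka_u}-1)\big)^{1/k}\le\exp\Big(p'\sum_ua_u\Big).
\end{equation}

Let $h\ge h_0$, and let $\sum'$ denote the sum over $u\le z$ and $v>z+h$ with $v-u\le R$. There are $\max\{x-h,0\}$ such pairs with $v-u=x\le R$. So by (\ref{sums}),
$${\sum}'J(v-u)\le\gamma\log(R/h),\qquad{\sum}'\tilde J(v-u)\le\delta\gamma\log(R/h)+O(1).$$
The families $(\xi_u)_{u\le z}$ and $(\xi_v)_{v>z+h}$ are independent. The terms of $\sum'J(v-u)$ with a given $u$, or with a given $v$, add up to at most $T(h_0)$. So we can apply (\ref{holder}) first to the $\xi_u$, with the $\xi_v$ fixed, and then to the $\xi_v$. The result is
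$$\E\exp\Big({\sum}'J(v-u)\xi_u\xi_v\Big)\le\exp\Big(p'^2{\sum}'J(v-u)\Big)\le(R/h)^{\gamma p'^2}.$$
This proves (\ref{moment}) for $h\ge h_0$. For $h<h_0$ it follows from the bound $F(z,z+h)\le F(z,z+h_0)+h_0(T(1)+\tilde T(1))$. \hs

\subsection{Proof of Theorem \ref{lower}}

Consider the event that $[2R,3R)$ contains a gap and the event that $[-3R,-2R)$ contains a gap. For large $R$, the first is determined by short and extra edges inside $(0,\infty)$, together with short edges inside $(0,\infty)$ which fix the relevant weights $\mu$. The same holds for the second with $(-\infty,0)$. So the two events are independent, and by Lemma \ref{gap} both occur with probability at least $c^2$.

Condition on the short edges and on the extra edges of length at most $R$. By (\ref{far}), the probability that no longer extra edge meets $[-3R,3R]$ is at least
$$\exp\big(-2(6R+1)(T(R)+\tilde T(R))\big)\ge c',$$
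where $c'>0$ does not depend on $R$.

If all three events occur, with gaps $z_1<z_2$, then no edge of $G$ leaves the interval $(z_1,z_2]$. This interval contains $[-2R,2R]$ and is contained in $[-3R,3R]$. This happens with probability at least $c^2c'$ for arbitrarily large $R$, which contradicts Fact \ref{escape}. \hs

\subsection{Proof of Theorem \ref{main}}

If $\kappa=0$, Theorem \ref{lower} shows that $\theta$ vanishes identically. Assume that $\kappa>0$. Then $H_{J_0}(N)\ge H(N)/A\ge c(1+\log N)$ for some $c>0$ and all $N\ge1$. By Lemma \ref{log}, the kernel $\beta J_0$ percolates for large $\beta$, so $\beta_c<\infty$.

Theorem \ref{lower} gives $\beta\theta(\beta)^2\ge1/\kappa$ for all $\beta>\beta_c$. By right-continuity, the same holds at $\beta_c$. Finally, if $\beta_c\theta(\beta_c)^2>10^8A/\kappa$, then $\theta(\beta_c)>0$ and Theorem \ref{upper} applies at $\beta_c$. It gives percolation at some $\beta'<\beta_c$, which is impossible. \hs

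\end{document}
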